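\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}{Observation}
\newtheorem{problem}{Problem}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Tur\'an problems with bounded tiling number for arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
For a graph $F$, let $tF$ denote the union of $t$ vertex-disjoint copies of $F$. The asymptotic value of $\ex(n,tF)$ in the whole range of $t$ was found by Erd\H{o}s and Gallai (1959) for $F=K_2$, by Allen, B\"ottcher, Hladk\'y and Piguet (2015) for $F=K_3$, and by Hou, Hu, Liu and Zhang (2025) for $F=K_4$. It is also known for some bipartite graphs. In this paper, we solve the asymptotic problem for every graph $F$. We prove that $\ex(n,tF)=f_F(t/n)n^2+o(n^2)$, where $f_F$ is the value of an explicit optimization over one pattern with at most $7(\Delta(F)+1)$ vertices. The function $f_F$ has finitely many pieces, each a polynomial of degree at most two with rational coefficients, and it can be computed exactly from $F$. For every bipartite $F$, we show that a clique together with isolated vertices, or a complete multipartite graph, is asymptotically extremal. We obtain analogous results when a further non-bipartite graph is forbidden.
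\end{abstract}

\section{Introduction}

For a graph $G$, we write $e(G)$, $\Delta(G)$ and $\chi(G)$ for its number of edges, maximum degree and chromatic number. Given a family $\mathcal F$ of graphs, $\ex(n,\mathcal F)$ is the largest size of an $n$-vertex graph with no subgraph in $\mathcal F$. The Tur\'an graph $T(n,\ell)$ is the balanced complete $\ell$-partite graph on $n$ vertices. An \emph{$F$-tiling} of size $t$, denoted by $tF$, consists of $t$ vertex-disjoint copies of $F$. Throughout the paper, $F$ has $h\ge2$ vertices and $1\le t\le n/h$. Isolated vertices of $F$ do not affect $\ex(n,tF)$ in this range, so we assume that there are none.

The Erd\H{o}s--Stone theorem~\cite{ES} gives $\ex(n,tF)$ up to $o(n^2)$ when $t=o(n)$. For $t$ linear in $n$, Koml\'os~\cite{Kom} found the asymptotic minimum degree that forces $tF$, for every $F$. The corresponding question for the number of edges goes back to Erd\H{o}s and Gallai~\cite{EG}, who solved it for $F=K_2$, and to Erd\H{o}s~\cite{Erd} and Moon~\cite{Moon}, who treated cliques for small $t$.

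\begin{problem}\label{prob}
Given a graph $F$, determine $\ex(n,tF)$ up to $o(n^2)$ for all $1\le t\le n/h$.
\end{problem}

Already for triangles, four different constructions are needed.

\begin{theorem}[Allen, B\"ottcher, Hladk\'y and Piguet~\cite{ABHP}]\label{thm:abhp}
With $\beta=t/n$,
\[
\frac{\ex(n,tK_3)}{n^2}=o(1)+
\begin{cases}
\frac14+\frac\beta2-\frac{\beta^2}4,& 0\le\beta\le\frac29,\\[2pt]
\frac14+2\beta^2,& \frac29\le\beta\le\frac14,\\[2pt]
2\beta-2\beta^2,& \frac14\le\beta\le\frac{5+\sqrt3}{22},\\[2pt]
\frac12-3\beta+9\beta^2,& \frac{5+\sqrt3}{22}\le\beta\le\frac13.
\end{cases}
\]
\end{theorem}

\noindent In fact, they found the exact value for large $n$. Hou, Hu, Liu and Zhang~\cite{HHLZ} solved Problem~\ref{prob} for $K_4$, where five constructions occur, and described the general problem as extremely challenging. For results on more general $F$ when $t/n$ is small, see~\cite{HLLYZ}. For bipartite graphs, the following bound is known.

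\begin{theorem}[Grosu and Hladk\'y~\cite{GH}]\label{thm:gh}
If $F$ is bipartite with colour classes of sizes $a\le b$, then
\[
\ex(n,tF)\le\max\left\{\binom{at}2+at(n-at),\binom{(a+b)t}2\right\}+o(n^2).
\]
\end{theorem}

\noindent This is tight for $K_{a,b}$, but not for every bipartite graph. Chen, Liu, Sun and Wang~\cite{CLSW} solved Problem~\ref{prob} for the six-vertex tree with two adjacent vertices of degree three. There a complete bipartite graph is asymptotically extremal for small $t/n$, which disproved a conjecture of Lang~\cite{Lang}.

In this paper, we solve Problem~\ref{prob} for all $F$. We need some definitions. A \emph{pattern} is a finite graph $T$ in which loops are allowed. A \emph{blow-up} of $T$ replaces each looped vertex by a clique and each other vertex by an independent set, possibly empty, and completely joins the sets of adjacent vertices. A \emph{distribution} on $T$ is a non-negative vector $x\in\mathbb R^{V(T)}$ with sum $1$. We put
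\[
e(T,x)=\tfrac12x^{\mathsf T}A_Tx,
\]
where $A_T$ is the adjacency matrix, with diagonal entry $1$ at each loop. A \emph{cover} of $T$ is a non-negative vector $w\in\mathbb R^{V(T)}$ such that
\[
\sum_{u\in V(F)}w_{\varphi(u)}\ge1\qquad\text{for every homomorphism }\varphi:F\to T.
\]
The triple $(T,w,x)$ is \emph{$\beta$-feasible} if $w$ is a cover, $x$ is a distribution and $x\cdot w\le\beta$.

A proper colouring with positive integers is a \emph{Grundy colouring} if every vertex has neighbours of all colours smaller than its own. The \emph{Grundy number} of $F$ is the largest number of colours in such a colouring. We always denote it by $k$. Clearly $2\le k\le\Delta(F)+1$.

\begin{definition}\label{def:stair}
The \emph{staircase} $S_k$ is the pattern with seven blocks $I,P_1,P_2,P_3,Q_1,Q_2,Q_3$. Each block has $k$ vertices, exactly one of which has a loop. Two distinct vertices are adjacent unless one lies in $P_i$ and the other in $Q_j$ with $i\le j$. For $\beta\ge0$, define
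\[
f_F(\beta)=\max\{e(T,x): T\text{ is an induced subpattern of }S_k,\ (T,w,x)\text{ is $\beta$-feasible}\}.
\]
\end{definition}

The covers of $T$ form a rational polyhedron, and $x\cdot w$ is minimized at one of its vertices. So only finitely many pairs $(T,w)$ have to be considered, and the maximum exists.

\begin{theorem}\label{thm:main}
For every graph $F$, uniformly for $1\le t\le n/h$,
\[
\ex(n,tF)=f_F(t/n)\,n^2+o(n^2),
\]
and some $tF$-free blow-up of $S_k$ has this many edges. The function $f_F$ is continuous. The interval $[0,1/h]$ splits into finitely many intervals, on each of which $f_F$ is a polynomial of degree at most two with rational coefficients. The intervals and the polynomials can be computed from $F$.
\end{theorem}

The regularity lemma alone gives an approximation within $\eps n^2$ by patterns whose order grows as $\eps\to0$. In Theorem~\ref{thm:main}, one fixed pattern gives the limit exactly.

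For bipartite graphs the answer is much simpler. Let $W(F)$ be the polyhedron of all vectors $w\in\mathbb R^k$ such that $0=w_1\le w_2\le\dots\le w_k$ and $\sum_{u\in V(F)}w_{c(u)}\ge1$ for every proper colouring $c:V(F)\to[k]$.

\begin{theorem}\label{thm:bip}
Let $F$ be bipartite. For $0\le\beta\le1/h$,
\begin{equation}\label{eq:bip}
f_F(\beta)=\frac12\max\left\{h^2\beta^2,\ 1-\min_{w,x}\sum_{i=1}^{k-1}x_i^2\right\},
\end{equation}
where $w$ ranges over the vertices of $W(F)$ and $x$ over the distributions on $[k]$ with $x\cdot w\le\beta$. In particular, $\ex(n,tF)$ is attained up to $o(n^2)$ by $K_{ht-1}$ together with isolated vertices, or by a $tF$-free complete multipartite graph.
\end{theorem}

Since $k$ is bounded in terms of the maximum degree, the tiles need not be isomorphic.

\begin{corollary}\label{cor:mixed}
For all $\eps>0$ and $c\ge2$, the following holds for sufficiently large $n$. Let $J$ be a non-empty graph on at most $n$ vertices, each of whose components has between $2$ and $c$ vertices. Then some $J$-free $n$-vertex blow-up of $S_{\Delta(J)+1}$ has at least $\ex(n,J)-\eps n^2$ edges. If $J$ is bipartite, this graph can be taken to be a clique together with isolated vertices, or complete multipartite.
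\end{corollary}

Alon and Frankl~\cite{AF} determined $\ex(n,\{tK_2,K_{\ell+1}\})$. Recently, Liu, Guo and Wang~\cite{LGW} proved that $\ex(n,\{tK_2,L\})=\ex(2t-1,L)$ when $\chi(L)>3$, $n$ is large and $t/n$ is close to $1/2$. Our last result gives the asymptotic answer when the matching is replaced by any tiling.

\begin{theorem}\label{thm:forb}
Let $L$ be a graph with $\chi(L)=\ell+1\ge3$. Let $f_{F,\ell}(\beta)$ be the maximum of $e(T,x)$ over all $\beta$-feasible triples in which $T$ is loopless, $\ell$-colourable and has at most $2\ell$ vertices. Then, uniformly for $1\le t\le n/h$, the following statements hold:
\begin{enumerate}[label=(\roman*)]
\item $\ex(n,\{tF,L\})=f_{F,\ell}(t/n)\,n^2+o(n^2)$, and
\item if $F$ is bipartite, this value is attained up to $o(n^2)$ by $T(ht-1,\ell)$ together with isolated vertices, or by a $tF$-free complete multipartite graph with at most $\ell$ parts.
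\end{enumerate}
\end{theorem}

Our method has a parallel in the argument of Liu, Guo and Wang~\cite{LGW}. They treat the matching number as a budget, and they replace vertices of small degree by clones of typical vertices while keeping a certificate that the budget is respected. For general tilings we use a fractional cover as the certificate, following Hladk\'y, Hu and Piguet~\cite{HHP}, and each clone inherits the weight of its original. Cloning goes back to Zykov~\cite{Zyk}, and its weighted form to Motzkin and Straus~\cite{MS}. Symmetrization under an additional constraint appears in~\cite{AF} and in the work of F\"uredi and Maleki~\cite{FM}. Definiteness of minimal optimal matrices was used for multigraph problems by Sidorenko~\cite{Sid}. Our main observation is that a single budget leaves room for only one non-positive direction of the relevant quadratic form, and that this forces the staircase.

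Section~2 contains the tools. We prove Theorems~\ref{thm:main} and~\ref{thm:forb}(i) in Section~3. The results on bipartite graphs and Corollary~\ref{cor:mixed} are proved in Section~4. Section~5 gives examples and open questions, with the calculations in the Appendix.

\section{Preliminaries}

We write $\one$ for the all-ones vector and $\ee_v$ for the unit vector at $v$. For a vector $x$ and a set $Q$, let $x(Q)=\sum_{v\in Q}x_v$ and $x_Q=\sum_{v\in Q}x_v\ee_v$. Given a pattern $T$, let
\[
B=\one\one^{\mathsf T}-A_T\qquad\text{and}\qquad\ip yz=y^{\mathsf T}Bz.
\]
Then $e(T,x)=\frac12(1-\ip xx)$ for every distribution $x$. The restriction of a cover to an induced subpattern is again a cover.

\begin{observation}\label{obs:zero}
If $(T,w,x)$ is $\beta$-feasible and $\beta<1/h$, then $T$ has a cover $w'$ with $x\cdot w'\le x\cdot w$ and $\min_vw'_v=0$, whose entries are in the same order as those of $w$.
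\end{observation}

\begin{proof}
Let $a=\min_vw_v<1/h$ and $w'=(w-a\one)/(1-ha)$. Since $F$ has $h$ vertices, $w'$ is a cover. The inequality $x\cdot w'\le x\cdot w$ follows from $h\,x\cdot w\le1$.
\end{proof}

\begin{lemma}\label{lem:blowup}
If $(T,w,x)$ is $\frac{t-1}n$-feasible, then some $tF$-free $n$-vertex blow-up of $T$ has at least $e(T,x)n^2-O(|V(T)|\,n)$ edges.
\end{lemma}

\begin{proof}
As $(t-1)/n<1/h$, we may assume by Observation~\ref{obs:zero} that $w_z=0$ for some $z$. Replace each $v\ne z$ by $\lfloor x_vn\rfloor$ vertices and $z$ by all remaining vertices. This blow-up has the required number of edges. Give each of its vertices the weight of its original. The total weight is at most $t-1$, while every copy of $F$ has weight at least $1$. Hence there is no $tF$.
\end{proof}

For $\ell\in\{2,3,\dots\}\cup\{\infty\}$, let $g_\ell(\beta)$ be the supremum of $e(T,x)$ over all $\beta$-feasible triples in which $T$ is loopless and $K_{\ell+1}$-free. For $\ell=\infty$ the last condition is void. There is no bound on the order of $T$ here.

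We use the following standard combination of Szemer\'edi's regularity lemma with the embedding lemma.

\begin{theorem}[see Koml\'os and Simonovits~\cite{KS}]\label{thm:reg}
For all $\gamma>0$ and $c\ge1$, there are $M$ and $n_0$ such that the following holds. For every graph $G$ on $n\ge n_0$ vertices, there are disjoint sets $V_1,\dots,V_q\subseteq V(G)$ of a common size $m$, with $q\le M$ and $qm\ge(1-\gamma)n$, and a loopless graph $R$ on $[q]$ such that
\begin{enumerate}[label=(\roman*)]
\item $e(G)\le e(R)m^2+\gamma n^2$, and
\item if $J$ has at most $c$ vertices, $\varphi:J\to R$ is a homomorphism, and $U_i\subseteq V_i$ has size at least $\gamma m$ for each $i$, then $G$ contains a copy of $J$ in which every vertex $u$ lies in $U_{\varphi(u)}$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:reduce}
Let $\gamma>0$, let $n$ be sufficiently large, and let $G$ be a $tF$-free graph on $n$ vertices. Then
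\[
e(G)\le\bigl(g_\ell(t/n+3\gamma)+\gamma\bigr)n^2
\]
holds with $\ell=\infty$. If $G$ is also $L$-free for a fixed graph $L$ with $\chi(L)\ge3$, then it holds with $\ell=\chi(L)-1$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:reg} with $c\ge h$, and also $c\ge|V(L)|$ in the second case. In that case $R$ is $K_{\ell+1}$-free by (ii). Let $w$ be a cover of $R$ of minimum total weight $\nu$. Clearly $\nu\le q$. By linear programming duality, there are numbers $y_\varphi\ge0$, indexed by the homomorphisms $\varphi:F\to R$, such that
\[
\sum_\varphi y_\varphi=\nu\qquad\text{and}\qquad\sum_\varphi y_\varphi|\varphi^{-1}(i)|\le1\quad\text{for all }i\in[q].
\]
For each $\varphi$, use (ii) to remove $\lfloor(1-\gamma)my_\varphi\rfloor$ disjoint copies of $F$ placed according to $\varphi$, one at a time. This is possible because at most $(1-\gamma)m$ vertices of each $V_i$ are ever used. Thus $t>(1-\gamma)m\nu-M^h$. Since $qm\ge(1-\gamma)n$, we get $\nu/q\le t/n+3\gamma$ for large $n$.

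Let $x$ be the uniform distribution on $[q]$. Then $(R,w,x)$ is $(t/n+3\gamma)$-feasible and $e(R)m^2\le e(R,x)n^2$. The lemma follows from (i).
\end{proof}

Given $T$, $w$ and $\beta$, call $x$ \emph{critical} if it maximizes $e(T,x)$ among the distributions with $x\cdot w\le\beta$, and every such maximizer has only positive entries. Passing from $x$ to $x+\delta$ with $\one\cdot\delta=w\cdot\delta=0$ replaces some vertices of a blow-up by clones of others at no cost to the budget. The next lemma describes the situation in which this no longer helps.

\begin{lemma}\label{lem:critical}
Let $x$ be critical and $Z=\{\delta:\one\cdot\delta=w\cdot\delta=0\}$. Then
\begin{enumerate}[label=(\roman*)]
\item $\ip x\delta=0$ for all $\delta\in Z$, that is, $Bx=\mu\one-\lambda w$ for some reals $\mu,\lambda$, and
\item $\ip\delta\delta>0$ for all non-zero $\delta\in Z$.
\end{enumerate}
If $x\cdot w<\beta$, then both statements hold for $Z=\{\delta:\one\cdot\delta=0\}$, with $\lambda=0$.
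\end{lemma}

\begin{proof}
Take either choice of $Z$ and let $0\ne\delta\in Z$. For small $|s|$, the vector $x+s\delta$ is a distribution within the budget. Hence $\ip x\delta=0$ and
\[
e(T,x+s\delta)=e(T,x)-\tfrac12s^2\ip\delta\delta.
\]
Suppose that $\ip\delta\delta\le0$. Choose the sign of $\delta$ so that $w\cdot\delta\le0$, and increase $s$ from $0$ until an entry of $x+s\delta$ vanishes. We obtain a maximizer with a zero entry, a contradiction.
\end{proof}

A \emph{twin set} in a pattern is a set of pairwise adjacent vertices without loops, all having the same neighbours outside the set.

\begin{lemma}\label{lem:merge}
Let $(T,w,x)$ be $\beta$-feasible, and let $\{v_1,\dots,v_m\}$ be a twin set with $m\ge k$ and $w_{v_1}\le\dots\le w_{v_m}$. Delete $v_{k+1},\dots,v_m$, add their masses to $x_{v_k}$, and put a loop at $v_k$. The resulting triple $(T',w',x')$ is $\beta$-feasible, and $e(T',x')\ge e(T,x)$.
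\end{lemma}

\begin{proof}
It is clear that $x'\cdot w'\le x\cdot w$ and $e(T',x')\ge e(T,x)$. We show that $w'$ is a cover. Let $\varphi:F\to T'$ be a homomorphism and $X=\varphi^{-1}(\{v_1,\dots,v_k\})$. Colour $\varphi^{-1}(v_i)$ with $i$ for $i<k$, and give the vertices of $\varphi^{-1}(v_k)$ the distinct colours $k,k+1,\dots$. This is a proper colouring of $F[X]$.

As long as possible, lower the colour of one vertex while keeping the colouring proper. We end with a Grundy colouring $c$ of $F[X]$. It extends greedily to a Grundy colouring of $F$, so it uses only colours in $[k]$. Define $\psi(u)=v_{c(u)}$ for $u\in X$, and $\psi(u)=\varphi(u)$ otherwise. Since the $v_i$ form a twin set, $\psi$ is a homomorphism from $F$ to $T$. Moreover, $w_{\psi(u)}\le w'_{\varphi(u)}$ for every $u$. Therefore $\sum_uw'_{\varphi(u)}\ge1$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:forb}(i)}

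Fix $\beta\ge0$, $\ell$ and a positive integer $N$. Consider the $\beta$-feasible triples in which $T$ is loopless, $K_{\ell+1}$-free and has at most $N$ vertices. A single vertex of weight $0$ gives such a triple. Weights larger than $1$ can be lowered to $1$, so by compactness $e(T,x)$ has a maximum over these triples. We call a triple \emph{minimal} if it attains this maximum and, subject to that, has the fewest vertices.

Thus $g_\ell(\beta)$ is the supremum of $e(T,x)$ over the minimal triples, as $N$ varies. In a minimal triple $x$ is critical, because a vertex of mass zero could be deleted. The following lemma is the main step.

\begin{lemma}\label{lem:structure}
Let $(T,w,x)$ be a minimal triple and let $H$ be the complement of $T$. Then $V(T)$ has a partition into possibly empty sets $I,P_1,P_2,P_3,Q_1,Q_2,Q_3$ such that the edges of $H$ are exactly the pairs joining $P_i$ and $Q_j$ with $i\le j$.
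\end{lemma}

\begin{proof}
Since $T$ is loopless, $B$ is the sum of the identity matrix and $A_H$.

\medskip
\noindent{\bf Claim.} There is no two-dimensional subspace on which $\ip yy\le0$.
\medskip

Let $Z=\{\delta:\one\cdot\delta=w\cdot\delta=0\}$. This space has codimension at most two and does not contain $x$. Hence $Z+\mathbb Rx$ has codimension at most one. We have $\ip xx\ge\sum_vx_v^2>0$. By Lemma~\ref{lem:critical}, for $\delta\in Z$ and $s\in\mathbb R$, not both zero,
\[
\ip{\delta+sx}{\delta+sx}=\ip\delta\delta+s^2\ip xx>0.
\]
Every two-dimensional subspace contains a non-zero vector of $Z+\mathbb Rx$. This proves the Claim.

\medskip
The Claim excludes the following four induced subgraphs of $H$. In each case we use only vectors supported on the subgraph.
\begin{enumerate}[label=(\alph*)]
\item \emph{A triangle.} The corresponding submatrix of $B$ is the all-ones matrix. The form vanishes on the plane of vectors with sum zero.
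\item \emph{Two disjoint edges $pq$ and $p'q'$.} The form vanishes on the span of $\ee_p-\ee_q$ and $\ee_{p'}-\ee_{q'}$.
\item \emph{A $5$-cycle.} The submatrix has the eigenvalue $1+2\cos(4\pi/5)<0$ with multiplicity two.
\item \emph{The bipartite graph on $p_1,\dots,p_4,q_1,\dots,q_4$ with edges $p_iq_j$ for $i\le j$.} Let
\[
(y_{p_1},y_{p_2},y_{p_3},y_{p_4})=(1,0,-1,-1),\qquad(y_{q_1},y_{q_2},y_{q_3},y_{q_4})=(-1,-1,0,1).
\]
Then $y_{p_i}+\sum_{j\ge i}y_{q_j}=0$ for all $i$, and $y_{q_j}+\sum_{i\le j}y_{p_i}=0$ for all $j$. So $y$ is in the kernel of the submatrix, and the form vanishes on the span of $y$ and $\ee_{p_1}-\ee_{q_1}$.
\end{enumerate}

A shortest odd cycle of $H$ would be induced, and an induced cycle of length at least seven contains (b). By (a)--(c), the graph $H$ is therefore bipartite. Let $I$ be its set of isolated vertices, and let $P,Q$ be the sides of a bipartition of $H-I$.

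By (b), the neighbourhoods of any two vertices of $P$ are comparable under inclusion. List the distinct neighbourhoods as $N_1\supsetneq\dots\supsetneq N_a$ and put $N_{a+1}=\varnothing$, so that $N_1=Q$. Let $P_i=\{p\in P:N_H(p)=N_i\}$ and $Q_i=N_i\setminus N_{i+1}$ for $i\in[a]$. These sets are non-empty, and the edges of $H$ are the pairs joining $P_i$ and $Q_j$ with $i\le j$. Finally, (d) gives $a\le3$.
\end{proof}

The condition in the Claim is close to that of having at most two non-negative adjacency eigenvalues, which was studied by Oboudi~\cite{Obo}. His classification is not needed here.

\begin{lemma}\label{lem:equal}
We have $g_\infty=f_F$, and $g_\ell=f_{F,\ell}$ for finite $\ell$. These functions are continuous on $[0,\infty)$.
\end{lemma}

\begin{proof}
Let $(T,w,x)$ be a minimal triple for $\ell=\infty$. Each of the seven sets in Lemma~\ref{lem:structure} is a twin set. Apply Lemma~\ref{lem:merge} in turn to those with at least $k$ vertices. The resulting pattern is an induced subpattern of $S_k$. Hence $g_\infty(\beta)\le f_F(\beta)$.

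Conversely, take any $\beta$-feasible triple. Replace each looped vertex $v$ by $m$ pairwise adjacent clones without loops, each of weight $w_v$ and mass $x_v/m$. The new pattern has a weight-preserving homomorphism to the old one, so the new triple is $\beta$-feasible. Its density is smaller by at most $1/(2m)$. Letting $m\to\infty$ gives $g_\infty(\beta)\ge f_F(\beta)$.

Now let $\ell$ be finite and let $(T,w,x)$ be minimal. By Lemma~\ref{lem:structure}, the complement of $T$ is bipartite. So $V(T)$ is a union of two cliques, and $|V(T)|\le2\ell$. By K\H{o}nig's theorem, the chromatic number of the complement of a bipartite graph equals its clique number. Thus $T$ is $\ell$-colourable and $g_\ell\le f_{F,\ell}$. The reverse inequality is immediate.

In both cases, $g_\ell(\beta)$ is a maximum over finitely many pairs $(T,w)$ and over the distributions $x$ with $x\cdot w\le\beta$. It is non-decreasing, and compactness shows that it is right-continuous. For $0<\beta<\beta'$, take a $\beta'$-feasible triple, multiply its masses by $\beta/\beta'$, and put the remaining mass on a new isolated vertex of weight $0$. No homomorphism from $F$ uses this vertex, so $g_\ell(\beta)\ge(\beta/\beta')^2g_\ell(\beta')$. This gives left-continuity.
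\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:blowup}, \ref{lem:reduce} and~\ref{lem:equal}, for every $\gamma>0$ and all large $n$,
\[
f_F\Bigl(\frac{t-1}n\Bigr)n^2-O(n)\le\ex(n,tF)\le\Bigl(f_F\Bigl(\frac tn+3\gamma\Bigr)+\gamma\Bigr)n^2,
\]
and the lower bound is given by a blow-up of $S_k$. Since $f_F$ is uniformly continuous on $[0,1]$, the asymptotic formula follows.

It remains to describe $f_F$. Let $\mathcal P$ consist of the pairs $(T,w)$ obtained as follows: choose an induced subpattern $T'$ of $S_k$ and a vertex of its polyhedron of covers, and restrict both to a non-empty subset of $V(T')$. The set $\mathcal P$ is finite and computable, and all its weights are rational.

For $(T,w)\in\mathcal P$, consider the affine space $\{x:\one\cdot x=1\}$. If $w$ is not constant, consider also $\{x:\one\cdot x=1,\ w\cdot x=\beta\}$. Keep such a space if the form is positive definite on its direction space. This condition does not depend on $\beta$. On each space that we keep, $\ip xx$ has a unique stationary point $x(\beta)$, which is an affine function of $\beta$ with rational coefficients. The set of $\beta\in[0,1/h]$ for which $(T,w,x(\beta))$ is $\beta$-feasible is empty or a closed interval with rational ends. On this interval, $e(T,x(\beta))$ is a rational polynomial of degree at most two, and it is at most $f_F(\beta)$.

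We claim that $f_F$ is the upper envelope of these finitely many partial functions. Given $\beta$, choose $(T,w)\in\mathcal P$ and $x$ attaining $f_F(\beta)$, with $|V(T)|$ as small as possible. Then $x$ is critical. If $x\cdot w<\beta$ or $w$ is constant, Lemma~\ref{lem:critical} shows that the first space was kept and that $x$ is its stationary point. Otherwise the same holds for the second space. This proves the claim. The envelope can be computed by comparing finitely many rational polynomials of degree at most two, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forb}(i)]
A blow-up of a loopless $\ell$-colourable pattern is $L$-free. So the lower bound follows from Lemma~\ref{lem:blowup} and the upper bound from Lemma~\ref{lem:reduce}, together with Lemma~\ref{lem:equal} as above.
\end{proof}

\section{Proof of Theorems~\ref{thm:bip} and~\ref{thm:forb}(ii) and Corollary~\ref{cor:mixed}}

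When $F$ is bipartite, every edge of the pattern uses up part of the budget. Together with one well-chosen cloning step, this removes almost all of the staircase.

\begin{lemma}\label{lem:bip}
Let $F$ be bipartite, let $\beta<1/h$, and let $(T,w,x)$ be a minimal triple. Then either $T$ is complete, or $T$ consists of an isolated vertex and a clique $C$ with $x(C)\le h\beta$.
\end{lemma}

\begin{proof}
Let $H$ be the complement of $T$. For each edge $uv$ of $T$, we can map the two sides of $F$ to $u$ and $v$ in either order. Adding the two inequalities gives $w_u+w_v\ge2/h$.

Let $z$ be a vertex of least weight. Then $w_z\le\beta<1/h$. Put $\omega=h(w-w_z\one)/(1-hw_z)$ and $U=N_T(z)$. Then
\begin{equation}\label{eq:omega}
\omega\ge0,\qquad\omega_z=0,\qquad\omega_u\ge2\ \text{ for all }u\in U,\qquad x\cdot\omega<1.
\end{equation}
The vectors $\one,\omega$ span the same space as $\one,w$. So Lemma~\ref{lem:critical}(i) and (ii) hold with $\omega$ in place of $w$. Write $Bx=\mu\one-\lambda\omega$.

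\medskip
\noindent{\bf Claim.} If $U\ne\varnothing$, then $T$ is complete.
\medskip

Suppose that $U\ne\varnothing$ and $H$ has an edge. We choose a vertex $u\in U$ and a vertex $p\in\{z,u\}$ as follows.
\begin{enumerate}[label=(\Alph*)]
\item If $z$ has a neighbour in $H$, let $p=z$ and let $u$ be any vertex of $U$.
\item Otherwise $U=V(T)\setminus\{z\}$. Let $p=u$ be a vertex of least weight among those that are not isolated in $H$.
\end{enumerate}
Let $Q=N_H(p)$. This set is non-empty and contains neither $z$ nor $u$. Define
\[
y=x(Q)\ee_p-x_Q\qquad\text{and}\qquad D=-\omega\cdot y=\sum_{q\in Q}x_q(\omega_q-\omega_p)\ge0.
\]
Thus $y$ replaces $Q$ by clones of $p$, and $D$ is the weight that this saves. In case (A), $Q$ is disjoint from $U$ and $\omega_p=0$. In case (B), $Q\subseteq U$ and $\omega_p\ge2$. In both cases, \eqref{eq:omega} gives
\begin{equation}\label{eq:budget}
x\cdot\omega\ge2x(U)+D.
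\end{equation}

We have $\ip y{\ee_p}=0$, and $\ip y{\ee_v}=-x(Q\cap N_H(v))\le0$ for every $v\notin Q\cup\{p\}$. Therefore
\begin{equation}\label{eq:yy}
\ip yy=-\ip y{x_Q}\le-\ip yx=-\lambda D.
\end{equation}
Moreover, $\ip y{\ee_z}=0$ in both cases. Let $m=-\ip y{\ee_u}$. Then $m=x(Q\cap N_H(u))$ in case (A), and $m=0$ in case (B). In both cases $m$ is the mass of the non-neighbours of $u$ in $T$ that lie outside $U$. Hence $(Bx)_u\le x(U)+m$, while $(Bx)_z=1-x(U)$. It follows that
\begin{equation}\label{eq:lambda}
\lambda\omega_u=(Bx)_z-(Bx)_u\ge1-2x(U)-m.
\end{equation}

We now spend the saved weight on replacing part of $z$ by clones of $u$. Let $s=D/\omega_u\ge0$ and $\delta=y+s(\ee_u-\ee_z)$. Then $\one\cdot\delta=\omega\cdot\delta=0$, and $\delta\ne0$ because it is negative on $Q$. Since $uz\in E(T)$, we have $\ip{\ee_u-\ee_z}{\ee_u-\ee_z}=2$. By Lemma~\ref{lem:critical}(ii) and \eqref{eq:yy},
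\[
0<\ip\delta\delta=\ip yy-2sm+2s^2\le s(2s-2m-\lambda\omega_u).
\]
Thus $2s>\lambda\omega_u+2m\ge1-2x(U)$ by \eqref{eq:lambda}. As $D=s\omega_u\ge2s$, inequality \eqref{eq:budget} yields $x\cdot\omega>1$. This contradicts \eqref{eq:omega} and proves the Claim.

\medskip
Suppose now that $T$ is not complete. By the Claim, $z$ is isolated in $T$. The graph $H$ has no triangle by Lemma~\ref{lem:structure}, so $C=V(T)\setminus\{z\}$ is a clique of $T$.

Assume that $x_C\cdot w<x(C)/h$. Apply Observation~\ref{obs:zero} to $T[C]$ with the distribution $x_C/x(C)$. We obtain a cover $w'$ of $T[C]$ with $x_C\cdot w'\le x_C\cdot w$ and $w'_{z'}=0$ for some $z'\in C$. Moving the mass of $z$ to $z'$ gives a $\beta$-feasible triple on $T[C]$ whose density is at least $e(T,x)$. This contradicts minimality. Hence $x(C)\le h\,x_C\cdot w\le h\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
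For the lower bound, take a looped vertex of weight $1/h$ and mass $h\beta$, together with an isolated vertex of weight $0$. This gives $f_F(\beta)\ge h^2\beta^2/2$. Next, every $w\in W(F)$ is a cover of $K_k$. By Lemma~\ref{lem:merge}, it remains a cover when a loop is added at the vertex $k$. The resulting pattern is a block of $S_k$, and its density is $\frac12(1-\sum_{i<k}x_i^2)$.

For the upper bound, we may assume that $\beta<1/h$, since $f_F\le1/2$. By Lemma~\ref{lem:equal}, it suffices to bound $e(T,x)$ for a minimal triple $(T,w,x)$ with $\ell=\infty$. If $T$ is not complete, then $e(T,x)\le h^2\beta^2/2$ by Lemma~\ref{lem:bip}.

Let $T$ be complete. If it has fewer than $k$ vertices, extend it to $K_k$ by vertices of weight $1$ and mass $0$. Apply Lemma~\ref{lem:merge} to the whole vertex set, and then Observation~\ref{obs:zero}. We obtain $w'\in W(F)$ and a distribution $x'$ on $[k]$ with
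\[
x'\cdot w'\le\beta\qquad\text{and}\qquad e(T,x)\le\frac12\Bigl(1-\sum_{i<k}(x'_i)^2\Bigr).
\]
We may replace $w'$ by a vertex of $W(F)$ that minimizes $x'\cdot w'$. This proves \eqref{eq:bip}. A blow-up of a block is complete multipartite, so the last assertion follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:blowup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forb}(ii)]
Let $\beta=(t-1)/n$. By Lemma~\ref{lem:equal}, a minimal triple $(T,w,x)$ with $N=2\ell$ attains $f_{F,\ell}(\beta)$. If $T$ is complete, then it has at most $\ell$ vertices, and we use Lemma~\ref{lem:blowup}. Otherwise Lemma~\ref{lem:bip} gives $e(T,x)\le\frac12(1-\frac1\ell)h^2\beta^2$, because $|C|\le\ell$. In this case $T(ht-1,\ell)$ has at least $e(T,x)n^2-O(n)$ edges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixed}]
Let $M$ be the number of connected graphs on at most $c$ vertices, and let $t=\lfloor\eps n/(4cM)\rfloor$. Write $J$ as the disjoint union of $tF$ and $J'$, where $J'$ has fewer than $t$ components of each isomorphism type. Then $J'$ has at most $\eps n/4$ vertices, and the order of $F$ is bounded in terms of $\eps$ and $c$. If $F$ is empty, omit it in what follows. With $r=\chi(J)$, we claim that
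\[
\ex(n,J)\le\max\{\ex(n,tF),\,e(T(n,r-1))\}+\eps n^2/2.
\]
Indeed, let $G$ have more edges than this. Deleting at most $\eps n/4$ vertices destroys at most $\eps n^2/4$ edges. So the Erd\H{o}s--Stone theorem allows us to remove the components of $J'$ one at a time. More than $\ex(n,tF)$ edges remain, and they contain $tF$. Thus $J\subseteq G$.

The graph $T(n,r-1)$ and all $tF$-free graphs are $J$-free. Both $r$ and the Grundy number of $F$ are at most $\Delta(J)+1$. The corollary now follows from Theorems~\ref{thm:main} and~\ref{thm:bip}, applied to the finitely many possible graphs $F$.
\end{proof}

\section{Concluding remarks}

For $F=K_{a,b}$ with $a\le b$, we have $k=2$, and the only vertex of $W(F)$ is $(0,1/a)$. So Theorem~\ref{thm:bip} contains Theorem~\ref{thm:gh}. The following graphs show that other bipartite graphs behave quite differently.

\begin{definition}
For $a>b\ge1$, let $F_{a,b}$ be the blow-up of the path on four vertices whose parts have sizes $a,b,b,a$, in this order.
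\end{definition}

The tree studied in~\cite{CLSW} is $F_{2,1}$. It has two regimes, as does $K_{a,b}$. In general there can be many more.

\begin{proposition}\label{prop:examples}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item For $F=F_{3,2}$,
\[
f_F(\beta)=
\begin{cases}
5\beta-25\beta^2,&0\le\beta\le\frac1{20},\\[2pt]
\frac1{20}+3\beta-5\beta^2,&\frac1{20}\le\beta\le\frac{5-\sqrt{10}}{30},\\[2pt]
4\beta-8\beta^2,&\frac{5-\sqrt{10}}{30}\le\beta\le\frac2{29},\\[2pt]
50\beta^2,&\frac2{29}\le\beta\le\frac1{10}.
\end{cases}
\]
\item For every $s$, there is a bipartite graph $F$ such that $f_F$ has at least $s$ distinct polynomial pieces.
\end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{app}. In the second range of (i), the construction is the join of a clique with two independent sets of different sizes.

All our results are asymptotic, and for non-bipartite $F$ the answer is a finite optimization rather than a closed formula. The constructions for Theorem~\ref{thm:abhp} can be chosen within the blocks $I$, $P_1$ and $Q_1$. We have not determined how many steps of the staircase are needed in general. It would also be interesting to know whether the error term in Theorem~\ref{thm:main} can be replaced by $O(n^{2-c})$ for some $c=c(F)>0$.

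\appendix

\section{Proof of Proposition~\ref{prop:examples}}\label{app}

Let $F$ be the disjoint union of $F_{a_1,b_1},\dots,F_{a_m,b_m}$, and suppose that the numbers $\kappa_i=1-b_i/a_i$ are strictly increasing. In a Grundy colouring, vertices with the same neighbourhood receive the same colour. Up to reversal, the Grundy colourings of the four-vertex path are $1212$ and $1231$. Hence $k=3$.

Give the three colours the prices $0$, $1-\kappa$ and $1$, where $0\le\kappa\le1$. Some cheapest proper colouring is a Grundy colouring, so its cost is
\[
\psi(\kappa)=\sum_{i=1}^m\min\{(a_i+b_i)(1-\kappa),\ b_i(2-\kappa)\}.
\]
The $i$th minimum equals its first term exactly when $\kappa\ge\kappa_i$. Therefore the vertices of $W(F)$ are the vectors $(0,1-\kappa,1)/\psi(\kappa)$ with $\kappa\in\{0,\kappa_1,\dots,\kappa_m\}$.

For such a vertex, the condition $x\cdot w\le\beta$ reads $x_1+\kappa x_2\ge1-\beta\psi(\kappa)$. By the Cauchy--Schwarz inequality, the minimum of $x_1^2+x_2^2$ is $\Phi(\kappa)^2$, where
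\[
\Phi(\kappa)=\frac{1-\beta\psi(\kappa)}{\sqrt{1+\kappa^2}},
\]
provided that
\begin{equation}\label{eq:inside}
(1+\kappa)\bigl(1-\beta\psi(\kappa)\bigr)\le1+\kappa^2.
\end{equation}
If \eqref{eq:inside} fails, then by convexity the minimum is attained with $x_3=0$.

\medskip
(i) Here $h=10$, $\kappa_1=1/3$, $\psi(1/3)=10/3$ and $\psi(0)=4$. For $\kappa=1/3$, condition \eqref{eq:inside} is $\beta\ge1/20$. This vertex gives the density $\frac1{20}+3\beta-5\beta^2$ for $\beta\ge1/20$, and $5\beta(1-5\beta)$ for $\beta\le1/20$. The vertex with $\kappa=0$ gives $4\beta-8\beta^2$, and the clique gives $50\beta^2$. Taking the maximum proves (i).

\medskip
(ii) Let $m=3s$, $a_i=3N$ and $b_i=2N-i$. Fix $\tau\in(1/2,3/5)$, put $\beta=\tau/h$, and let $N\to\infty$. Then $\kappa_i\to1/3$, $\psi(\kappa_i)/h\to1/3$ and $\psi(0)/h\to2/5$. So the competing densities tend to those of (i) at the point $\tau/10$. At that point \eqref{eq:inside} is strict for $\kappa=1/3$, and this vertex is strictly better than $\kappa=0$ and than the clique. Hence for large $N$, in a neighbourhood of $\beta$,
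\[
f_F=\frac12\Bigl(1-\min_{i\in[m]}\Phi(\kappa_i)^2\Bigr).
\]
On the interval $(\kappa_j,\kappa_{j+1})$ we have $\psi'/h\to-(2m+3j)/(10m)$. Therefore, uniformly on this interval,
\[
(\log\Phi)'\to\frac{\tau(2m+3j)}{10m(1-\tau/3)}-\frac3{10}=\frac{3\bigl(\tau(m+j)-m\bigr)}{10m(1-\tau/3)}.
\]
Consequently, if $\frac m{m+j}<\tau<\frac m{m+j-1}$ and $N$ is large, then $\kappa_j$ is the unique minimizer. For each of the $s$ indices $j$ with $2s<j\le3s$, this range of $\tau$ lies in $(1/2,3/5)$. Choose one $\tau$ from each range, and take $N$ large enough for all of them. We obtain $s$ distinct polynomial pieces of $f_F$.\qed

\end{document}
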